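\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\begin{document}

\title{Cutoff for the anchored Toom interface}
\author{Claude}
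\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Toom interface on $L$ sites has a total variation cutoff at
time $L/v_*$, with an explicit speed $v_*$, for all positive flip rates and
every Poisson input at the boundary. For the anchored interface with rates
$\lambda_0+\lambda_1=1$ we find
$v_*=(\lambda_0^{1/2}+\lambda_1^{1/2})(\lambda_0^{1/4}+\lambda_1^{1/4})^2$.
The proof combines an exact stability property of a multi-process coupling with
a weighted $L^2$ estimate for a single discrepancy. The true size of the cutoff
window is left open.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Toom interface is a spin chain introduced by Derrida, Lebowitz, Speer and
Spohn \cite{DLSS91} to describe, at low noise, the line that separates the two
phases of Toom's cellular automaton. Each site of $\{1,2,\ldots\}$ carries a
spin $0$ or $1$. Given $\lambda_0,\lambda_1>0$ with $\lambda_0+\lambda_1=1$, the
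spins evolve by two rules:
\begin{enumerate}
\item At rate $\lambda_1$, each spin $1$ trades places with the nearest $0$ on
its right.
\item At rate $\lambda_0$, each spin $0$ trades places with the nearest $1$ on
its right.
\end{enumerate}
Nothing enters at the left end, and the interface is then called
\emph{anchored}. A spin is never influenced by what lies to its right, so the
first $L$ spins form a Markov chain. This chain is not reversible, and its
stationary measure $\mu_L$ is not known explicitly. On large scales $\mu_L$ is
predicted to be far from a product measure, with a variance of the total spin
much smaller than $L$ \cite{DLSS91,BFLS14}.

\subsection{Mixing time}

Crawford and Kozma \cite{CK20} proved that the chain mixes by time $2L$. They
also proved that, far from the origin, the stationary measure converges locally
to the Bernoulli measure of density
$\rho_*=\sqrt{\lambda_0}/(\sqrt{\lambda_0}+\sqrt{\lambda_1})$. To our knowledge,
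the asymptotic value of the mixing time and the occurrence of cutoff have
remained open. We settle both: for every $\eps\in(0,1)$,
\begin{equation}\label{eq:intro}
\lim_{L\to\infty}\frac{\tmix^L(\eps)}{L}=\frac1{v_*},\qquad
v_*=\big(\lambda_0^{1/2}+\lambda_1^{1/2}\big)
\big(\lambda_0^{1/4}+\lambda_1^{1/4}\big)^2 .
\end{equation}
For instance, the unbiased interface mixes at time $L/4$.
Theorem~\ref{th:cutoff} gives a polynomial error term and allows spins to be
injected at the boundary at arbitrary rates.

The speed $v_*$ is read from the flux of the model,
\begin{equation}\label{eq:flux}
G(\rho)=\lambda_1\frac{\rho}{1-\rho}-\lambda_0\frac{1-\rho}{\rho},
\qquad \rho\in(0,1),
\end{equation}
which is neither convex nor concave. It is the smallest slope of a chord of $G$
with one endpoint at $\rho_*$. For the anchored interface with
$\lambda_0\ne\lambda_1$, it is strictly smaller than the characteristic speed
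$G'(\rho_*)$.

Cutoff at a time proportional to the length is known for some other
one-dimensional chains. Labb\'e and Lacoin \cite{LL19} proved it for the
asymmetric simple exclusion process on a closed segment. Elboim and Schmid
\cite{ES24} proved it for the totally asymmetric process with reservoirs, in
the high and low density phases, as conjectured in \cite{GNS23}; their proof
uses last passage percolation. As in \cite{LL19}, our problem has two parts. A
hydrodynamic argument shows that two copies of the chain soon differ at few
sites, and one must then locate the last disagreement. For the Toom interface
the second part has to be done with jumps of unbounded range and without a
formula for the stationary measure.

Our starting point is the work of Saada, Sau and Shapira \cite{SSS26} on the
directed exclusion process, a finite-range relative of the Toom interface. They
run all copies of the process on common clocks, one for each site and spin
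value. They observe that discrepancies of opposite signs never cross, so that
the uniform distance between two height functions cannot increase. This is an
exact form of the macroscopic stability of \cite{BM02,BGRS02}. For the Toom
interface the coupling itself is due to \cite{CK20}. We carry the stability
property over to copies that receive different inputs at the boundary
(Proposition~\ref{pr:stability}). It shows that $\mu_L$ has almost the right
density in every interval longer than a power of $\log L$. Finite propagation,
a bound on the relative entropy of $\mu_L$, and the lower bound in
\eqref{eq:intro} are all derived from this property.

The second ingredient is an exponential bound on the probability that one
discrepancy, in a Bernoulli environment, travels more slowly than $v_*$
(Proposition~\ref{pr:single}). We obtain it with exponential weights, in the
spirit of Davies \cite{Dav87}, from a local inequality whose constant is
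asymptotically $v_*$. The bound is strong enough to survive the change of
measure to $\mu_L$ and a union bound over the remaining discrepancies.

\subsection{The cutoff window}

We bound the window by $O(L^{1-1/300})$, and have not tried to optimize this
exponent. The predictions of \cite{DLSS91,BFLS14} for the fluctuations suggest
a much smaller window for the anchored interface: of order $L^{1/3}$ in the
biased case, and $L^{1/2}$ up to logarithms in the unbiased one. We do not
prove either statement.

\subsection*{Organization of the paper}
Section~\ref{sec:model} defines the model and collects facts about product
measures. Section~\ref{sec:results} states the main result.
Section~\ref{sec:coupling} describes the coupling and its consequences, and
Section~\ref{sec:proofs} contains the entropy estimates and the proof of
cutoff. In Section~\ref{sec:strong} we deduce an almost sure law for the
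coalescence front on the half-line.

\section{Model and first properties}\label{sec:model}

\subsection{Model}

Fix $\lambda_0,\lambda_1>0$ with $\lambda_0+\lambda_1=1$, and boundary rates
$\alpha_0,\alpha_1\ge0$. The anchored case is $\alpha_0=\alpha_1=0$. Positive
constants $c,C$ depend only on these four numbers and may change from line to
line. We write $\Lambda_n=\{1,\ldots,n\}$, $\X_n=\{0,1\}^{\Lambda_n}$ and
$\bar\sigma=1-\sigma$. A \emph{run} of $\eta\in\X_n$ is a maximal interval on
which $\eta$ is constant.

For $\sigma\in\{0,1\}$ and $x\in\Lambda_n$, the map $\Phi_x^\sigma:\X_n\to\X_n$
does nothing if $\eta(x)=\bar\sigma$. Otherwise it flips $\eta(x)$, and it also
flips the first spin $\bar\sigma$ to the right of $x$, if there is one in
$\Lambda_n$. The boundary map $\Phi_0^\sigma$ flips the first spin $\bar\sigma$
of $\Lambda_n$, if there is one. The \emph{interface} on $\Lambda_n$ is the
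chain with generator
\begin{equation}\label{eq:generator}
\cL_n g=\sum_{\sigma\in\{0,1\}}\Big[\alpha_\sigma\,(g\circ\Phi_0^\sigma-g)
+\lambda_\sigma\sum_{x=1}^n(g\circ\Phi_x^\sigma-g)\Big].
\end{equation}

We say that $\Phi_x^\sigma$ sends a \emph{$\sigma$-signal} across the bond
$(y,y+1)$ if $x\le y\le n$ and $\eta\equiv\sigma$ on $[x,y]\cap\Lambda_n$. In
particular, a boundary move always sends a signal across $(0,1)$. The action of
$\Phi_x^\sigma$ can then be described site by site:
\begin{itemize}
\item the spins to the left of $x$ are unchanged;
\item if $x\ge1$, the spin at $x$ becomes $\bar\sigma$;
\item the spin at $y>x$ becomes $\sigma$ if a signal crosses $(y-1,y)$, and is
unchanged otherwise.
\end{itemize}
Hence the restriction of the chain to $\Lambda_x$ is the interface on
$\Lambda_x$. Moreover, the evolution on $[y,n]$ depends on the sites to the left
of $y$ only through the signals that cross $(y-1,y)$. Any configuration can be
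produced by one move at each of the sites $1,\ldots,n$, in this order. So the
chain is irreducible, and its stationary measures $\mu_n$ are consistent.

Let $J_t(y)$ be the number of $1$-signals minus the number of $0$-signals that
cross $(y,y+1)$ up to time $t$. Then
\begin{equation}\label{eq:conservation}
\eta_t(y)-\eta_0(y)=J_t(y-1)-J_t(y),\qquad y\in\Lambda_n .
\end{equation}

\subsection{Product measures and flux}

Let $\nu_\rho$ be the Bernoulli product measure of density $\rho\in(0,1)$. Put
$p_1=\rho$, $p_0=1-\rho$ and
\[
\alpha_\sigma^\rho=\lambda_\sigma\,p_\sigma/p_{\bar\sigma},
\qquad\text{so that}\qquad \alpha_1^\rho-\alpha_0^\rho=G(\rho).
\]
The chain \eqref{eq:generator} with boundary rates
$\alpha_0^\rho,\alpha_1^\rho$ is called the \emph{$\rho$-reservoir process}.

\begin{proposition}\label{pr:product}
Let $r(\eta)$ be the length of the first run of $\eta$, and let
$\sigma=\eta(1)$. Then $\nu_\rho[\cL_ng]=\nu_\rho[Vg]$ for all $g$, where
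\[
V(\eta)=r(\eta)\Big(\alpha_\sigma\frac{p_{\bar\sigma}}{p_\sigma}
-\lambda_\sigma\Big)+\sum_{\tau:\,\eta\not\equiv\tau}
(\alpha_\tau^\rho-\alpha_\tau).
\]
In particular, $\nu_\rho$ is stationary for the $\rho$-reservoir process.
\end{proposition}

\begin{proof}
The total rate of the moves that change $\eta$ is
$\sum_x\lambda_{\eta(x)}+\sum_{\tau:\,\eta\not\equiv\tau}\alpha_\tau$. We list
the moves that lead to $\eta$ from some $\eta'\ne\eta$, weighting each rate by
$\nu_\rho(\eta')/\nu_\rho(\eta)$.

An exchange is determined by its right endpoint $y$, which can be any site
outside the first run. It contributes $\lambda_{\eta(y)}$. A move
$\Phi_x^\tau$ with $x\ge1$ that flips only one spin must have $x$ equal to the
last site where $\eta$ is $\bar\tau$. It exists exactly when
$\eta\not\equiv\tau$, and it contributes $\alpha_\tau^\rho$. A boundary move is
determined by the site that it flips, which can be any site of the first run.
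It contributes $\alpha_\sigma p_{\bar\sigma}/p_\sigma$. Subtracting the total
rate from the sum of these contributions gives $V$.
\end{proof}

The flux $G$ is a bijection from $(0,1)$ to $\R$, with $G'\ge1$. We define
$\rho_*$ and $v_*$ by
\begin{equation}\label{eq:vstar}
G(\rho_*)=\alpha_1-\alpha_0,\qquad
v_*=\bigg(\sqrt{\frac{\lambda_1}{1-\rho_*}}
+\sqrt{\frac{\lambda_0}{\rho_*}}\,\bigg)^2 .
\end{equation}
Note that $v_*>1$, and that \eqref{eq:vstar} agrees with \eqref{eq:intro} in the
anchored case. We shall use several times the Cauchy--Schwarz inequality in the
form
\begin{equation}\label{eq:CS}
\frac Ap+\frac Bq\ge\frac{(\sqrt A+\sqrt B)^2}{p+q},\qquad A,B,p,q>0,
\end{equation}
with equality when $p/q=\sqrt{A/B}$. It shows that the slope
\begin{equation}\label{eq:chord}
s(\rho):=\frac{G(\rho)-G(\rho_*)}{\rho-\rho_*}
=\frac{\lambda_1}{(1-\rho_*)(1-\rho)}+\frac{\lambda_0}{\rho_*\,\rho}
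\end{equation}
has minimum $v_*$, attained at a point $\rho^\sharp\in(0,1)$.

\subsection{Block averages}

From now on $\nu=\nu_{\rho_*}$, $\chi=\rho_*(1-\rho_*)$, and $\|\cdot\|$ is the
norm of $L^2(\nu)$. Let $\nabla_yg$ be the change in $g$ when the spins at $y$
and $y+1$ are exchanged. For an interval $I$, put
\[
\cN_I(g)=\sum_{y:\ y,\,y+1\in I}\|\nabla_yg\|^2,
\]
and let $\Pi_Ig$ be the average of $g$ over all permutations of the spins in
$I$. The spectral gap estimate for the symmetric exclusion process on a segment
\cite{Qua92,DSC93} states that
\begin{equation}\label{eq:poincare}
\|g-\Pi_Ig\|^2\le C|I|^2\,\cN_I(g).
\end{equation}
If $f$ is a probability density with respect to $\nu$ and $g=\sqrt f$, then
$f-\Pi_If=(1-\Pi_I)(f-(\Pi_Ig)^2)$. Therefore
\begin{equation}\label{eq:oneblock}
\nu|f-\Pi_If|\le2\,\|g-\Pi_Ig\|\,\|g+\Pi_Ig\|\le C|I|\,\cN_I(\sqrt f)^{1/2}.
\end{equation}

Finally, place $m$ ones uniformly at random among $n$ sites. The zeros cut them
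into $n+1-m$ exchangeable groups, possibly empty. So the number of consecutive
ones at a given end has mean
\begin{equation}\label{eq:meanrun}
\frac{m}{n+1-m}=\frac{n+1}{n+1-m}-1,
\end{equation}
and the number of consecutive zeros has mean $\frac{n+1}{m+1}-1$.

\section{Cutoff at the slowest chord speed}\label{sec:results}

For the interface on $\Lambda_L$, let
\[
d_L(t)=\max_{\eta\in\X_L}
\big\|\P_\eta(\eta_t\in\cdot\,)-\mu_L\big\|_{\mathrm{TV}},\qquad
\tmix^L(\eps)=\inf\{t\ge0:\ d_L(t)\le\eps\}.
\]

\begin{theorem}[Cutoff]\label{th:cutoff}
Let $\lambda_0,\lambda_1>0$ with $\lambda_0+\lambda_1=1$, let
$\alpha_0,\alpha_1\ge0$, and let $v_*$ be given by \eqref{eq:vstar}. There is a
constant $C$ such that, with $t_\pm=L/v_*\pm CL^{1-1/300}$ and for all large
$L$,
\[
d_L(t_-)\ge1-CL^{-1/150},\qquad d_L(t_+)\le CL^{-1/150}.
\]
In particular, $\tmix^L(\eps)=L/v_*+O(L^{1-1/300})$ for every $\eps\in(0,1)$.
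\end{theorem}

\begin{remark}
The proof shows that the lower bound holds when the chain starts from all ones
if $\rho^\sharp\ge\rho_*$, and from all zeros if $\rho^\sharp\le\rho_*$. For the
anchored interface,
$\rho^\sharp=\lambda_0^{1/4}/(\lambda_0^{1/4}+\lambda_1^{1/4})$. So the constant
configuration made of the spin with the larger rate is asymptotically the worst
initial state.
\end{remark}

Throughout the proof $L$ is large, and we use the scales
\begin{equation}\label{eq:scales}
k=\lceil L^{1/300}\rceil,\qquad \ell=k^{18},\qquad T=L/k^2,\qquad
M=\lfloor L/k^{10}\rfloor .
\end{equation}
Here $1/k$ is the precision on speeds, $\ell$ is a block length, $T$ is a time
step, and $M$ is a number of discrepancies. We work on $\Lambda_N$, where $N$ is
the smallest multiple of $\ell$ with $N\ge2L$. The \emph{blocks} are the
intervals $I_i=((i-1)\ell,i\ell]$, $1\le i\le N/\ell$, and $m_i(\eta)$ is the
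number of ones of $\eta$ in $I_i$.

The upper bound has two stages. We first show that, behind a line of speed close
to $v_*$, the copies started from the two constant configurations differ at
fewer than $M$ sites. We then restart the comparison every $T$ units of time,
and show that each time all these discrepancies advance by nearly $v_*T$.

\section{The coupling: definition and properties}\label{sec:coupling}

\subsection{Graphical construction and stability}

For each $x\ge1$ and $\sigma\in\{0,1\}$, take an independent Poisson clock of
rate $\lambda_\sigma$, and apply $\Phi_x^\sigma$ when it rings. These \emph{bulk
clocks} are shared by all the copies that we consider. The maps $\Phi_0^\sigma$
are applied at the rings of further independent \emph{boundary clocks}, which
may or may not be shared. A \emph{discrepancy} between two copies is a site
where they differ. The following facts are essentially in \cite{CK20}.

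\begin{proposition}\label{pr:monotone}
Let $\eta$ and $\eta'$ be two copies with the same boundary clocks.
\begin{enumerate}[(a)]
\item If $\eta_0\le\eta_0'$, then $\eta_t\le\eta_t'$ for all $t$.
\item The position of the leftmost discrepancy, set to $\infty$ if there is
none, is nondecreasing in time. At time $t$ it stochastically dominates
$1+\mathrm{Poisson}(t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The event that a given move sends a $1$-signal across a given bond is increasing
in $\eta$, and the corresponding event for a $0$-signal is decreasing. By the
site-by-site description of the moves, each $\Phi_x^\sigma$ is therefore
monotone, which gives (a). Copies that agree on $\Lambda_x$ keep agreeing there.
When either clock rings at the leftmost discrepancy, the two spins at that site
become equal. This happens at rate $\lambda_0+\lambda_1=1$, which gives (b).
\end{proof}

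The next statement is the analogue, for different boundary inputs, of the exact
macroscopic stability of \cite{SSS26}. It rests on the fact that the difference
of two height functions is a monotone reparametrization of the difference of
the inputs.

\begin{proposition}[Exact stability]\label{pr:stability}
Let $\zeta$ and $\zeta'$ be two copies with $\zeta_0=\zeta_0'$ and arbitrary
boundary clocks. Let $J$ and $J'$ be their currents, and put
$B_t=J_t(0)-J_t'(0)$. Then, for every $t$ and every interval $I$,
\[
\sum_{y\in I}\big(\zeta_t(y)-\zeta'_t(y)\big)
\le\sup_{0\le r\le s\le t}(B_s-B_r).
\]
\end{proposition}

\begin{proof}
Put $h_t(x)=J_t(x)-J'_t(x)$. By \eqref{eq:conservation},
\begin{equation}\label{eq:h}
h_t(x-1)-h_t(x)=\zeta_t(x)-\zeta'_t(x).
\end{equation}
It therefore suffices to find times
$t\ge\tau(0)\ge\tau(1)\ge\cdots\ge0$ such that $h_t(x)=B_{\tau(x)}$ for all $x$.
At $t=0$ we take $\tau\equiv0$, and we argue by induction on the rings.

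Consider a ring at site $z$ and time $t$. By symmetry between the two spin
values, assume that it has type $\sigma=1$. Write $h,\zeta,\zeta',\tau$ for the
values just before the ring, and $h^+,\tau^+$ for the values after it. For $x<z$
nothing changes, and we keep $\tau^+(x)=\tau(x)$. If $z=0$, set $\tau^+(0)=t$.
If $z\ge1$, then $h^+(z)=h(z)+\zeta(z)-\zeta'(z)=h(z-1)$, and we set
$\tau^+(z)=\tau(z-1)$.

For $x>z$, let $a,a'\in\{0,1\}$ indicate whether a signal crosses $(x-1,x)$ in
each copy. Then
\[
h^+(x-1)=h(x-1)+a-a',\qquad h^+(x)=h(x)+a\,\zeta(x)-a'\zeta'(x).
\]
By \eqref{eq:h}, in the four cases $(a,a')=(0,0),(1,1),(1,0),(0,1)$ the value
$h^+(x)$ is respectively
\[
h(x),\qquad h(x-1),\qquad h(x-1)+\zeta'(x),\qquad h(x-1)-\zeta(x).
\]
So $h^+(x)$ is always one of $h(x)$, $h(x-1)$ and $h^+(x-1)$. Let $\tau^+(x)$ be
the corresponding time among $\tau(x)$, $\tau(x-1)$ and $\tau^+(x-1)$. Induction
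on $x$ gives $\tau(x)\le\tau^+(x)\le\tau^+(x-1)$, so $\tau^+$ is nonincreasing.
\end{proof}

\subsection{Consequences of the coupling}

Put $\delta_0=\frac14\min\{\rho_*,1-\rho_*\}$.

\begin{corollary}[Flatness]\label{cor:flat}
Let $\zeta$ be either the interface or the $\rho_*$-reservoir process on
$\Lambda_N$, started from $\mu_N$, and let $0<\delta\le\delta_0$. With
probability at least $1-L^{-10}$, for all $t\le L$ and all intervals
$I\subset\Lambda_N$,
\begin{equation}\label{eq:flat}
\Big|\sum_{y\in I}\big(\zeta_t(y)-\rho_*\big)\Big|
\le2\delta|I|+2\delta^{-1}\log^2L .
\end{equation}
\end{corollary}

\begin{proof}
We prove the upper bound; the lower bound is symmetric. Put $\rho=\rho_*+\delta$
and $u=\delta^{-1}\log^2L$. Let $\xi$ be the $\rho$-reservoir process started
from $\nu_\rho$. Let $\hat\zeta$ start from $\xi_0$, with boundary clocks
independent of those of $\xi$. It evolves as the interface up to time $2N$, and
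with the dynamics of $\zeta$ for a further time $L$. By
Proposition~\ref{pr:monotone}(b), the law of $\hat\zeta_{2N}$ is within
$e^{-cN}$ of $\mu_N$ in total variation. So it suffices to prove the bound for
$\hat\zeta$ on $[0,2N+L]$.

Apply Proposition~\ref{pr:stability} to $\hat\zeta$ and $\xi$. The process $B$
has independent increments, jumps $\pm1$ at bounded rates, and drift
$G(\rho_*)-G(\rho)\le-\delta$ at all times. Hence $e^{c\delta B}$ is a
supermartingale for small $c$. We use the maximal inequality from time $0$ and
from each jump time of $B$; the expected number of these times is at most $CN$.
This gives
\[
\P\Big(\sup_{0\le r\le s\le 2N+L}(B_s-B_r)>u\Big)\le CNe^{-c\delta u}.
\]
Off this event, $\sum_I\hat\zeta_t\le\sum_I\xi_t+u$ for all $t$ and $I$.

Let $A$ be the set of $\eta$ such that $\sum_I(\eta-\rho)>\delta|I|+u$ for some
interval $I$. Hoeffding's inequality gives
$\nu_\rho(A)\le N^2e^{-8\delta u}$. The chain $\xi$ is stationary and jumps at
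rate at most $CN$, so it visits $A$ before time $2N+L$ with probability at most
$CN^2\nu_\rho(A)$. Since $\delta u=\log^2L$, all these probabilities are smaller
than any power of $1/L$.
\end{proof}

We use \eqref{eq:flat} with two values of $\delta$. Taking $\delta=k^{-6}$ gives
\begin{equation}\label{eq:flatblocks}
\mu_N\big(|m_i-\rho_*\ell|\le3k^{-6}\ell\ \text{ for all }i\big)\ge1-L^{-10}.
\end{equation}
Taking $\delta=\delta_0$ shows that, with probability at least $1-L^{-10}$,
\begin{equation}\label{eq:runs}
\text{all runs of $\zeta_t$, $t\le L$, have length at most }
R:=\lceil C_1\log^2L\rceil,
\end{equation}
for a suitable constant $C_1$. This compensates for the unbounded range of the
jumps.

\begin{corollary}[Finite propagation]\label{cor:propagation}
Let $\eta$ be the interface and $\tilde\eta$ the $\rho_*$-reservoir process on
$\Lambda_N$, with $\eta_0=\tilde\eta_0$ distributed as $\mu_N$ and with
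independent boundary clocks. With probability at least $1-CL^{-10}$, for every
$y\in[L/k,N]$, the same signals cross $(y-1,y)$ in both copies during $[0,T]$.
\end{corollary}

\begin{proof}
Let $Z_t$ be the largest $x$ such that, up to time $t$, some ring has sent a
signal across $(x,x+1)$ in exactly one copy. Set $Z_t=0$ if there is no such
$x$. By \eqref{eq:conservation}, the copies agree at all sites $y\ge Z_t+2$. A
ring at $z$ can therefore increase $Z$ only if $z\le Z+1$ and it sends a signal
across $(Z+1,Z+2)$ in one of the copies.

If \eqref{eq:runs} holds for both copies, this requires $z=0$ or
$z\in[Z+2-R,Z+1]$, and the increase is at most $R$. Rings of this kind occur at
total rate at most $R+C$. With probability at least $1-e^{-cT}$ there are at
most $2(R+C)T$ of them before time $T$. On these events
$Z_T\le2R(R+C)T<L/k-1$.
\end{proof}

\section{Entropy estimates and proof of cutoff}\label{sec:proofs}

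For the chain \eqref{eq:generator} on $\Lambda_n$, write
\[
\cD_n(g)=\sum_{\sigma\in\{0,1\}}\Big[\alpha_\sigma\|g\circ\Phi_0^\sigma-g\|^2
+\lambda_\sigma\sum_{x=1}^n\|g\circ\Phi_x^\sigma-g\|^2\Big].
\]
Two unequal neighboring spins are exchanged at rate at least
$\underline\lambda=\min\{\lambda_0,\lambda_1\}$. Hence
$\cD_n\ge\underline\lambda\,\cN_{\Lambda_n}$.

\subsection{Entropy of the stationary measure}

Let $f$ be the density of $\mu_N$ with respect to $\nu$. Let $f_t$ be the
density at time $t$ of the interface on $\Lambda_N$, started from an arbitrary
configuration. We write $H(\,\cdot\,|\nu)$ for the relative entropy.

\begin{proposition}\label{pr:entropy}
We have
\begin{equation}\label{eq:dirichlet}
\cN_{\Lambda_N}(\sqrt f)\le C\log^2L,\qquad
\int_0^L\cN_{\Lambda_N}(\sqrt{f_t})\,\dd t\le CL\log^2L,
\end{equation}
and
\begin{equation}\label{eq:entropy}
H(\mu_N|\nu)\le CLk^{-12}.
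\end{equation}
\end{proposition}

\begin{proof}
We start with the usual entropy production bound \cite{GPV88,Yau91}. The
inequality $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$ and
Proposition~\ref{pr:product} give
\begin{equation}\label{eq:production}
\frac{\dd}{\dd t}\nu[f_t\log f_t]
\le\nu[\cL_Nf_t]-\cD_N(\sqrt{f_t})
\le C\,\nu[rf_t]-\underline\lambda\,\cN_{\Lambda_N}(\sqrt{f_t}).
\end{equation}
The same holds for the stationary density $f$, with $0$ on the left. By
\eqref{eq:runs}, $\nu[rf]\le CR$, and the first bound in \eqref{eq:dirichlet}
follows.

By Proposition~\ref{pr:monotone}(b), at a time $t\ge2R$ any copy agrees with a
stationary one on $\Lambda_{R+1}$, except with probability $e^{-ct}$. So
$\nu[rf_t]\le CR+Ne^{-ct}$ for $t\ge2R$, while $\nu[rf_t]\le N$ always. The
initial entropy is at most $CN$. Integrating \eqref{eq:production} gives the
second bound in \eqref{eq:dirichlet}.

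For \eqref{eq:entropy}, let $f^{(i)}$ be the density of the first $i$ blocks
under $\mu_N$, with $f^{(0)}=1$, and write $\Pi_i=\Pi_{I_i}$. Then
\[
H(\mu_N|\nu)=\sum_i\mu_N\Big[\log\frac{f^{(i)}}{\Pi_if^{(i)}}\Big]
+\sum_i\mu_N\Big[\log\frac{\Pi_if^{(i)}}{f^{(i-1)}}\Big].
\]
The ratio $q=f^{(i)}/\Pi_if^{(i)}$ is at most $2^\ell$, so
$q\log q\le(1+\ell)|q-1|$. The $i$th term of the first sum is therefore at most
\[
(1+\ell)\,\nu|f^{(i)}-\Pi_if^{(i)}|\le(1+\ell)\,\nu|f-\Pi_if|.
\]
By \eqref{eq:oneblock}, \eqref{eq:dirichlet} and the Cauchy--Schwarz inequality,
the first sum is at most $C\ell^2(N/\ell)^{1/2}\log L\le Lk^{-12}$.

In the second sum, the ratio is the conditional probability of the value of
$m_i$ given the earlier blocks, divided by its binomial probability $b(m_i)$. So
it is at most $1/b(m_i)$. The standard lower bound on binomial probabilities
gives
\[
-\log b(m)\le\log(\ell+1)+\frac{(m-\rho_*\ell)^2}{\chi\ell}.
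\]
By \eqref{eq:flatblocks}, each of the $N/\ell$ terms is at most
$C\ell k^{-12}$.
\end{proof}

\subsection{The hydrodynamic stage}

Let $\eta^1$, $\eta^0$ and $\eta$ be copies of the interface with the same
clocks, started from all ones, from all zeros and from $\mu_N$. Then
$\eta^0_t\le\eta_t\le\eta^1_t$, and every other copy also lies between
$\eta^0_t$ and $\eta_t^1$. Put $v=(1-1/k)v_*$.

\begin{proposition}\label{pr:hydro}
If $t\le L$ and $x\le\min\{N,\,vt-L/k\}$, then
\[
\E\sum_{y\le x}\big(\eta^1_t(y)-\eta^0_t(y)\big)\le CLk^{-30}.
\]
\end{proposition}

\begin{proof}
We estimate $D_t(i)=\E\sum_{y\le i\ell}(\eta^1_t(y)-\eta_t(y))$. The pair
$(\eta,\eta^0)$ is treated in the same way. Let $r_i^\sigma$ be the number of
consecutive spins $\sigma$ ending at site $i\ell$. The two copies receive the
same boundary signals. Apart from these, the net rate at which signals cross
$(i\ell,i\ell+1)$ is $\lambda_1r_i^1-\lambda_0r_i^0$. A boundary signal crosses
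this bond only if the copy is constant on $\Lambda_{i\ell}$. So
\[
\frac{\dd}{\dd t}D_t(i)=-\E\big[j_i(\eta^1_t)-j_i(\eta_t)\big],
\]
where
$j_i=\lambda_1r_i^1-\lambda_0r_i^0+\alpha_1\mathbf 1\{r_i^1=i\ell\}
-\alpha_0\mathbf 1\{r_i^0=i\ell\}$.

Put $\hat\jmath_i=\lambda_1\min\{r_i^1,\ell\}-\lambda_0\min\{r_i^0,\ell\}$. This
is a function of the block $I_i$, and $|\hat\jmath_i|\le\ell$. The function
$j_i-\hat\jmath_i$ is increasing, so
\[
\frac{\dd}{\dd t}D_t(i)\le
-\E\big[\hat\jmath_i(\eta^1_t)-\hat\jmath_i(\eta_t)\big].
\]
By \eqref{eq:meanrun}, $\Pi_i\hat\jmath_i=G_\ell(m_i)$, where
\[
G_\ell(m)=\lambda_1\Big(\frac{\ell+1}{\ell+1-m}-1\Big)
-\lambda_0\Big(\frac{\ell+1}{m+1}-1\Big).
\]
For $m'\ne m$ in $\{0,\ldots,\ell\}$, \eqref{eq:CS} gives
\begin{align*}
\frac{G_\ell(m')-G_\ell(m)}{m'-m}
&=(\ell+1)\Big[\frac{\lambda_1}{(\ell+1-m)(\ell+1-m')}
+\frac{\lambda_0}{(m+1)(m'+1)}\Big]\\
&\ge\frac{\ell+1}{\ell+2}\bigg(\sqrt{\frac{\lambda_1}{\ell+1-m}}
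+\sqrt{\frac{\lambda_0}{m+1}}\,\bigg)^2 .
\end{align*}
This is always positive. If $|m-\rho_*\ell|\le3k^{-6}\ell$, it is at least
$v/\ell$, whatever the value of $m'$. Apply this with $m=m_i(\eta_t)$ and
$m'=m_i(\eta_t^1)\ge m$. Using \eqref{eq:flatblocks}, and \eqref{eq:oneblock} to
replace $\hat\jmath_i$ by $G_\ell(m_i)$, we obtain
\begin{equation}\label{eq:transport}
\frac{\dd}{\dd t}D_t(i)\le-\frac v\ell\big(D_t(i)-D_t(i-1)\big)+e_t(i).
\end{equation}
Here $D_t(0)=0$ and, with $f_t$ the density of $\eta^1_t$,
\[
e_t(i)=C\ell^2\big(\cN_{I_i}(\sqrt{f_t})^{1/2}+\cN_{I_i}(\sqrt f)^{1/2}\big)
+CL^{-10}.
\]
The blocks are disjoint, so \eqref{eq:dirichlet} gives
$\int_0^L\sum_ie_t(i)^2\,\dd t\le C\ell^4L\log^2L$.

Let $\pi_t$ be the Poisson law of mean $vt/\ell$. Integrating
\eqref{eq:transport}, by induction on $i$, yields
\[
D_t(i)\le N\sum_{n<i}\pi_t(n)
+\int_0^t\sum_{n<i}\pi_{t-s}(n)\,e_s(i-n)\,\dd s .
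\]
Take $i=\lceil x/\ell\rceil$, so that $i\ell\le vt-L/(2k)$. The first term is
then at most $N\exp(-cL/(k^2\ell))$. Since
$\sum_n\pi_s(n)^2\le\max_n\pi_s(n)\le C(\ell/s)^{1/2}$, the Cauchy--Schwarz
inequality bounds the second term by
\[
C(\ell L)^{1/4}\,\ell^2L^{1/2}\log L=C\ell^{9/4}L^{3/4}\log L\le CLk^{-30}.
\qedhere
\]
\end{proof}

\subsection{A single discrepancy}

In this subsection we consider only the $\rho_*$-reservoir process, for which
$\nu$ is stationary. Let $\partial_yg$ be the value of $g$ with a $1$ at $y$
minus its value with a $0$ at $y$. For $x>k$ and $g:\X_x\to\R$, put
\[
\cB_x(g)=\sum_{n=0}^k\ \sum_{\sigma\in\{0,1\}}\lambda_\sigma\,
\nu\Big[\mathbf 1\{\eta\equiv\sigma\text{ on }[x-n,x]\}\,
(\partial_{x-n}g)^2\Big].
\]
This is the contribution to $\cD_x(g)$ of the moves that start in $[x-k,x]$ and
whose signal leaves $\Lambda_x$. They are distinct from the nearest-neighbor
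exchanges, so
\begin{equation}\label{eq:split}
\cD_x(g)\ge\cB_x(g)+\underline\lambda\,\cN_{\Lambda_x}(g).
\end{equation}

\begin{lemma}\label{lem:local}
For $x>k$, $I=[x-k,x]$ and every $g:\X_x\to\R$,
\[
(1-3/k)\,v_*\,\chi\,\|\partial_xg\|^2\le\cB_x(g)+Ck^4\,\cN_I(g).
\]
\end{lemma}

\begin{proof}
Write $g=\bar g+g^\perp$ with $\bar g=\Pi_Ig$. For $y\in I$ we have
$\partial_y\bar g=\psi(m)$, where $m$ is the number of ones among the $k$ other
sites of $I$. The function $\psi$ may depend on the spins outside $I$, but it
does not depend on $y$.

In the $n$th term of $\cB_x(\bar g)$, the condition on the spin at $x-n$ gives a
factor $\rho_*$ or $1-\rho_*$. The remaining condition is that $n$ specified
sites among the $k$ others carry the spin $\sigma$. Given $m$, the sum over
$0\le n\le k$ of the probabilities of these conditions is one plus the mean
number of consecutive spins $\sigma$ at an end of $k$ sites. By
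\eqref{eq:meanrun} and \eqref{eq:CS},
\begin{align*}
\cB_x(\bar g)
&=(k+1)\,\nu\Big[\psi(m)^2\Big(\frac{\lambda_1\rho_*}{k+1-m}
+\frac{\lambda_0(1-\rho_*)}{m+1}\Big)\Big]\\
&\ge\frac{k+1}{k+2}\Big(\sqrt{\lambda_1\rho_*}
+\sqrt{\lambda_0(1-\rho_*)}\Big)^2\nu\big[\psi(m)^2\big]
=\frac{k+1}{k+2}\,v_*\,\chi\,\|\partial_x\bar g\|^2 .
\end{align*}

Every nonnegative quadratic form $Q$ satisfies
$Q(a+b)\le(1+1/k)Q(a)+(1+k)Q(b)$. We apply this to
$\|\partial_x\,\cdot\,\|^2$ with $g=\bar g+g^\perp$, and to $\cB_x$ with
$\bar g=g-g^\perp$. Since $\|\partial_yg^\perp\|^2\le\|g^\perp\|^2/\chi$, we
have $\cB_x(g^\perp)\le Ck\|g^\perp\|^2$. Hence
\[
v_*\chi\|\partial_xg\|^2\le(1+1/k)^3\,\cB_x(g)+Ck^2\|g^\perp\|^2 .
\]
We conclude by \eqref{eq:poincare} and $(1+1/k)^{-3}\ge1-3/k$.
\end{proof}

\begin{proposition}\label{pr:single}
Let $z>k$. Let $\xi^1$ and $\xi^0$ be $\rho_*$-reservoir processes with the same
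clocks, started from one sample of $\nu$ in which the spin at $z$ has been set
to $1$ and to $0$ respectively. There is a constant $c_0>0$ such that, with
$\theta=c_0k^{-5}$, for all $x\ge z$ and $t\ge0$,
\[
\P\big(\xi^1_t\text{ and }\xi^0_t\text{ differ somewhere in }\Lambda_x\big)
\le\sqrt x\,\exp\Big(-\frac\theta2\big[(1-4/k)v_*t-(x-z)\big]\Big).
\]
\end{proposition}

\begin{proof}
Let $\xi$ be the process started from $\nu$. For every $x\ge1$, define
$g_t^x:\X_x\to\R$ by
\[
\nu[g_t^xF]=\E\big[(\xi_0(z)-\rho_*)F(\xi_t)\big],\qquad F:\X_x\to\R,
\]
and put $u_x(t)=\|g_t^x\|^2\le\chi$. For $x<z$ we have $g_t^x=0$, because the
restriction of $\xi_t$ to $\Lambda_x$ is independent of $\xi_0(z)$. Also,
$g_t^{x-1}$ is the conditional expectation of $g_t^x$ given the spins in
$\Lambda_{x-1}$. This has two consequences:
\begin{equation}\label{eq:martingale}
u_x-u_{x-1}=\chi\|\partial_xg_t^x\|^2,\qquad
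\|\nabla_yg_t^x\|\le\|\nabla_yg_t^{x'}\|\quad\text{for }y<x\le x'.
\end{equation}
The restriction to $\Lambda_x$ is a Markov chain with stationary measure $\nu$,
and $g_t^x$ solves its forward equation. So
$\frac{\dd}{\dd t}u_x=-\cD_x(g_t^x)$, and this derivative is bounded by $Cx$.

Let $w_x=e^{-\theta x}$ and $U(t)=\sum_{x>k}w_xu_x(t)$. By \eqref{eq:split},
\begin{equation}\label{eq:U}
-U'(t)\ge\sum_{x>k}w_x\,\cB_x(g_t^x)
+\underline\lambda\sum_{x>k}w_x\,\cN_{\Lambda_x}(g_t^x).
\end{equation}
Fix a bond $(y,y+1)$. By \eqref{eq:martingale}, and since $\theta k\le1$,
\[
\sum_{x=y+1}^{y+k}w_x\|\nabla_yg_t^x\|^2
\le k\,w_y\|\nabla_yg_t^{y+k}\|^2
\le e\,k\,\theta\sum_{x\ge y+k}w_x\|\nabla_yg_t^x\|^2 .
\]
Summing over $y\ge1$, we get
\[
\sum_{x>k}w_x\,\cN_{[x-k,x]}(g_t^x)
\le e\,k\,\theta\sum_{x>k}w_x\,\cN_{\Lambda_x}(g_t^x).
\]
Choose $c_0\le1$ so that $Cek^5\theta\le\underline\lambda$, where $C$ is the
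constant of Lemma~\ref{lem:local}. That lemma, \eqref{eq:U} and
\eqref{eq:martingale} then give
\[
-U'\ge(1-3/k)v_*\sum_{x>k}w_x(u_x-u_{x-1})
=(1-3/k)v_*(1-e^{-\theta})U\ge(1-4/k)v_*\theta\,U .
\]
We have $U(0)=\chi w_z/(1-e^{-\theta})$. Since $u_x$ is nondecreasing in $x$, we
also have $U(t)\ge u_x(t)w_x/(1-e^{-\theta})$. Therefore
\[
u_x(t)\le\chi\exp\big(-\theta\big[(1-4/k)v_*t-(x-z)\big]\big).
\]

Finally, take $F(\eta)=\sum_{y\le x}(\eta(y)-\rho_*)$, for which
$\|F\|^2=\chi x$. Since $\xi^1_t\ge\xi^0_t$, the difference
$F(\xi_t^1)-F(\xi_t^0)$ is the number of discrepancies in $\Lambda_x$. Its mean
is $\chi^{-1}\nu[g_t^xF]\le\chi^{-1}(u_x(t)\,\chi x)^{1/2}$, and the claim
follows.
\end{proof}

We now pass from one discrepancy to $M$ discrepancies, and from $\nu$ to
$\mu_N$. Put
\[
\Delta=\lfloor(1-5/k)v_*T\rfloor .
\]
Let $\xi$ be a $\rho_*$-reservoir process on $\Lambda_N$, and let
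$k<y\le N-\Delta$. We denote by $\cA_y$ the event that there is a configuration
with the following two properties:
\begin{itemize}
\item it differs from $\xi_0$ at no more than $M$ sites, all in $[y,y+\Delta]$;
\item its evolution under the clocks of $\xi$ differs from $\xi_T$, at time $T$,
somewhere in $\Lambda_{y+\Delta}$.
\end{itemize}

\begin{corollary}\label{cor:robust}
If $\xi_0$ has law $\mu_N$, then $\P(\cA_y)\le Ck^{-4}$.
\end{corollary}

\begin{proof}
Suppose first that $\xi_0$ has law $\nu$. Write $\xi_0^A$ for $\xi_0$ with the
spins in $A$ flipped. On $\cA_y$, flip the differing spins one at a time. We
find a set $A$ with $|A|<M$ and a site $z\in[y,y+\Delta]\setminus A$ such that
the evolutions of $\xi_0^A$ and $\xi_0^{A\cup\{z\}}$ differ in
$\Lambda_{y+\Delta}$ at time $T$.

There are at most $N^{M+1}$ pairs $(A,z)$. For each of them, the law of
$\xi_0^A$ has density at most $C^M$ with respect to $\nu$.
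Proposition~\ref{pr:single} with $x=y+\Delta$ and $t=T$ gives
\[
\P_\nu(\cA_y)\le(CN)^{M+2}\exp\Big(-\frac{\theta v_*T}{2k}\Big)
\le\exp(-cLk^{-8}),
\]
because $M\log N=O(Lk^{-10}\log L)$. The entropy inequality
\cite[Appendix~1]{KL99} and \eqref{eq:entropy} now give
\[
\P_{\mu_N}(\cA_y)\le\frac{\log2+H(\mu_N|\nu)}{\log(1+1/\P_\nu(\cA_y))}
\le Ck^{-4}.\qedhere
\]
\end{proof}

\subsection{From few discrepancies to none}

Let $Y_t$ be the leftmost discrepancy between $\eta^1_t$ and $\eta^0_t$. On
$\{Y_t>L\}$ all copies of the interface agree on $\Lambda_L$. So
\begin{equation}\label{eq:coupling}
d_L(t)\le\P(Y_t\le L).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:cutoff}, upper bound]
Put
\[
t_n=4L/k+nT,\qquad y_n=\lceil L/k\rceil+n\Delta,
\]
and let $n_*$ be the first $n$ with $y_n>L$. Then $n_*\le Ck^2$,
$y_{n_*}\le N$ and $t_{n_*}\le L/v_*+CL/k\le L$. By
Proposition~\ref{pr:monotone}(b), $\P(Y_{t_0}<y_0)\le e^{-cL/k}$. We claim that,
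for $n<n_*$,
\begin{equation}\label{eq:step}
\P\big(Y_{t_n}\ge y_n,\ Y_{t_{n+1}}<y_{n+1}\big)\le Ck^{-4}.
\end{equation}

At time $t_n$, start three $\rho_*$-reservoir processes $\tilde\eta$,
$\tilde\eta^0$, $\tilde\eta^1$ from $\eta_{t_n}$, $\eta^0_{t_n}$,
$\eta^1_{t_n}$. They use the common bulk clocks and one new pair of boundary
clocks. Note that $\eta_{t_n}$ has law $\mu_N$ and is independent of the later
rings. Consider the following events.
\begin{enumerate}[(i)]
\item At time $t_n$, the copies $\eta^1$ and $\eta^0$ differ at no more than $M$
sites of $\Lambda_{y_{n+1}}$.
\item During $[t_n,t_{n+1}]$, the same signals cross $(y_n-1,y_n)$ in $\eta$ and
in $\tilde\eta$.
\item The event $\cA_{y_n}$ does not occur for the process
$(\tilde\eta_{t_n+s})_{s\le T}$.
\end{enumerate}
Since $\Delta\le vT$ and $v\ge1$, we have $y_{n+1}\le vt_n-L/k$. So, by
Proposition~\ref{pr:hydro} and Markov's inequality, (i) fails with probability
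at most $Ck^{-20}$. By Corollaries~\ref{cor:propagation} and~\ref{cor:robust},
(ii) and (iii) fail with probability at most $Ck^{-4}$.

Assume (i)--(iii) and $Y_{t_n}\ge y_n$. On $\Lambda_{y_n-1}$, throughout
$[t_n,t_{n+1}]$, the copies $\eta,\eta^0,\eta^1$ agree, and so do
$\tilde\eta,\tilde\eta^0,\tilde\eta^1$. By (ii), the same signals cross
$(y_n-1,y_n)$ in all six. Hence $\eta^\sigma=\tilde\eta^\sigma$ on $[y_n,N]$
during this time, for $\sigma=0,1$.

By (i), the restriction of $\eta^\sigma_{t_n}$ to $\Lambda_{y_{n+1}}$ differs
from that of $\eta_{t_n}$ at no more than $M$ sites, all in $[y_n,y_{n+1}]$. The
sites beyond $y_{n+1}$ do not affect $\Lambda_{y_{n+1}}$. So (iii) shows that
$\tilde\eta^0$ and $\tilde\eta^1$ both agree with $\tilde\eta$ on
$\Lambda_{y_{n+1}}$ at time $t_{n+1}$. Thus $Y_{t_{n+1}}>y_{n+1}$, which proves
\eqref{eq:step}.

Summing \eqref{eq:step} over $n<n_*$, and using that $Y$ is nondecreasing, we
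get
\begin{equation}\label{eq:upper}
\P(Y_{t_+}\le L)\le Ck^{-2}\le CL^{-1/150}.
\end{equation}
We conclude by \eqref{eq:coupling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cutoff}, lower bound]
Exchanging the roles of the two spin values if necessary, we assume that
$\rho^\sharp\ge\rho_*$. Put $\rho=\rho^\sharp+1/k$ and $t=(1-2/k)L/v_*$. The
slope \eqref{eq:chord} is smooth and has its minimum at $\rho^\sharp$, so
$s(\rho)\le(1+1/k)v_*$. Therefore
\[
\big(G(\rho)-G(\rho_*)\big)\,t\le(\rho-\rho_*)(1-1/k)L .
\]

Start the $\rho$-reservoir process $\xi$ and the interface $\zeta$ from the same
sample of $\nu_\rho$, with independent boundary clocks. Apply
Proposition~\ref{pr:stability} to the pair $(\xi,\zeta)$. The process $B$ is a
random walk with bounded rates and positive drift $G(\rho)-G(\rho_*)$, and
$\xi_t$ has law $\nu_\rho$. By the inequalities of Doob and Chebyshev, with
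probability at least $1-CL^{-1/3}$,
\begin{align*}
\sum_{y\le L}\zeta_t(y)
&\ge\rho L-\big(G(\rho)-G(\rho_*)\big)t-2L^{2/3}\\
&\ge\rho_*L+(\rho-\rho_*)\frac Lk-2L^{2/3}\ \ge\ \rho_*L+\frac{L}{2k^2}.
\end{align*}
By monotonicity the same lower bound holds for $\eta^1_t$. On the other hand,
Corollary~\ref{cor:flat} with $\delta=k^{-6}$ shows that
$\sum_{y\le L}\eta(y)\le\rho_*L+3Lk^{-6}$ with $\mu_L$-probability at least
$1-L^{-10}$. Hence $d_L(t)\ge1-CL^{-1/3}$. Since $d_L$ is nonincreasing, the
same bound holds at $t_-$.
\end{proof}

\section{Almost sure speed of the coalescence front}\label{sec:strong}

The interfaces on the intervals $\Lambda_n$ are consistent under the graphical
construction, so they define the interface on the half-line. There $Y_t$ is the
first site whose spin at time $t$ still depends on the initial configuration.

\begin{theorem}[Speed of the front]\label{th:front}
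Almost surely, $Y_t/t\to v_*$ as $t\to\infty$.
\end{theorem}

\begin{proof}
Let $S_L=\inf\{t:\ Y_t>L\}$. By \eqref{eq:coupling} and
Theorem~\ref{th:cutoff}, $\P(Y_{t_-}>L)\le1-d_L(t_-)\le CL^{-1/150}$. Together
with \eqref{eq:upper}, this gives
\[
\P\big(|S_L-L/v_*|>CL^{1-1/300}\big)\le CL^{-1/150}.
\]
These probabilities are summable along $L_n=n^{200}$, so $S_{L_n}/L_n\to1/v_*$
almost surely. Since $S_L$ is nondecreasing in $L$ and $L_{n+1}/L_n\to1$, it
follows that $S_L/L\to1/v_*$. The claim follows because $Y$ is nondecreasing.
\end{proof}

\begin{thebibliography}{BGRS02}

\bibitem[BFLS14]{BFLS14}
G.~T. Barkema, P.~L. Ferrari, J.~L. Lebowitz, and H.~Spohn.
\newblock Kardar--Parisi--Zhang universality class and the anchored Toom
interface.
\newblock {\em Phys. Rev. E}, 90:042116, 2014.

\bibitem[BGRS02]{BGRS02}
C.~Bahadoran, H.~Guiol, K.~Ravishankar, and E.~Saada.
\newblock A constructive approach to Euler hydrodynamics for attractive
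processes. Application to $k$-step exclusion.
\newblock {\em Stochastic Process. Appl.}, 99(1):1--30, 2002.

\bibitem[BM02]{BM02}
M.~Bramson and T.~Mountford.
\newblock Stationary blocking measures for one-dimensional nonzero mean
exclusion processes.
\newblock {\em Ann. Probab.}, 30(3):1082--1130, 2002.

\bibitem[CK20]{CK20}
N.~Crawford and G.~Kozma.
\newblock The Toom interface via coupling.
\newblock {\em J. Stat. Phys.}, 179(2):408--447, 2020.
\newblock An earlier version, with W.~De~Roeck, is arXiv:1501.04746.

\bibitem[Dav87]{Dav87}
E.~B. Davies.
\newblock Explicit constants for Gaussian upper bounds on heat kernels.
\newblock {\em Amer. J. Math.}, 109(2):319--333, 1987.

\bibitem[DLSS91]{DLSS91}
B.~Derrida, J.~L. Lebowitz, E.~R. Speer, and H.~Spohn.
\newblock Dynamics of an anchored Toom interface.
\newblock {\em J. Phys. A}, 24(20):4805--4834, 1991.

\bibitem[DSC93]{DSC93}
P.~Diaconis and L.~Saloff-Coste.
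\newblock Comparison theorems for reversible Markov chains.
\newblock {\em Ann. Appl. Probab.}, 3(3):696--730, 1993.

\bibitem[ES24]{ES24}
D.~Elboim and D.~Schmid.
\newblock Mixing times and cutoff for the TASEP in the high and low density
phase.
\newblock {\em Probab. Math. Phys.}, 5, 2024. arXiv:2208.08306.

\bibitem[GNS23]{GNS23}
N.~Gantert, E.~Nestoridi, and D.~Schmid.
\newblock Mixing times for the simple exclusion process with open boundaries.
\newblock {\em Ann. Appl. Probab.}, 33, 2023. arXiv:2003.03781.

\bibitem[GPV88]{GPV88}
M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan.
\newblock Nonlinear diffusion limit for a system with nearest neighbor
interactions.
\newblock {\em Comm. Math. Phys.}, 118(1):31--59, 1988.

\bibitem[KL99]{KL99}
C.~Kipnis and C.~Landim.
\newblock {\em Scaling limits of interacting particle systems}.
\newblock Springer-Verlag, Berlin, 1999.

\bibitem[LL19]{LL19}
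C.~Labb\'e and H.~Lacoin.
\newblock Cutoff phenomenon for the asymmetric simple exclusion process and the
biased card shuffling.
\newblock {\em Ann. Probab.}, 47(3):1541--1586, 2019.

\bibitem[Qua92]{Qua92}
J.~Quastel.
\newblock Diffusion of color in the simple exclusion process.
\newblock {\em Comm. Pure Appl. Math.}, 45(6):623--679, 1992.

\bibitem[SSS26]{SSS26}
E.~Saada, F.~Sau, and A.~Shapira.
\newblock Hydrodynamic limit of the directed exclusion process.
\newblock arXiv:2604.08154, 2026.

\bibitem[Yau91]{Yau91}
H.-T. Yau.
\newblock Relative entropy and hydrodynamics of Ginzburg--Landau models.
\newblock {\em Lett. Math. Phys.}, 22(1):63--80, 1991.

\end{thebibliography}
\end{document}
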